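\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Expe}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hg}{\hat g}

\title{Mixing times of the open ASEP in all phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how long the asymmetric simple exclusion process on $N$ sites, in contact with two reservoirs, takes to reach stationarity, for every fixed asymmetry and all reservoir rates. The mixing time has order $N^{3/2}$ throughout the maximal current phase, including its boundary. In the high and low density phases there is cutoff at an explicit multiple of $N$. On the coexistence line the mixing time has order $N^2$ and there is no cutoff. The first two statements were conjectured by Gantert, Nestoridi and Schmid.
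\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main Results}
The open asymmetric simple exclusion process (ASEP) is the lattice counterpart of the KPZ equation with Neumann boundary conditions \cite{CS18,Par19}. It is a Markov chain $\eta_t$ on $\{0,1\}^N$. Particles jump to empty neighboring sites, at rate $1$ to the right and at rate $q$ to the left. Site $1$ is filled at rate $\alpha$ and emptied at rate $\gamma$. Site $N$ is emptied at rate $\beta$ and filled at rate $\delta$. We fix
\[
0\le q<1,\qquad \alpha,\beta>0,\qquad \gamma,\delta\ge0 .
\]
Let $\mu_N$ be the stationary measure, and set
\[
d_N(t)=\max_{\eta}\big\|\Prob_\eta(\eta_t\in\cdot)-\mu_N\big\|_{\mathrm{TV}},\qquad
\tmix^N(\eps)=\inf\{t:d_N(t)\le\eps\}.
\]
We say that there is \emph{cutoff} if $\tmix^N(\eps)/\tmix^N(\eps')\to1$ for all $\eps,\eps'\in(0,1)$.

The reservoirs enter the results through two numbers. For $\rho\in(0,1)$ put
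\[
j(\rho)=(1-q)\rho(1-\rho),\qquad
\alpha(\rho)=\frac{j(\rho)+\gamma\rho}{1-\rho},\qquad
\beta(\rho)=\frac{j(\rho)+\delta(1-\rho)}{\rho},
\]
and $j_*=j(\frac12)$. The function $\alpha(\cdot)$ is increasing and $\beta(\cdot)$ is decreasing. The reservoir densities are $\rho_L=\sup\{\rho:\alpha(\rho)\le\alpha\}$ and $\rho_R=\inf\{\rho:\beta(\rho)\le\beta\}$. Define
\begin{equation}\label{eq:ab}
a=\big(\tfrac12-\rho_L\big)_+,\qquad b=\big(\rho_R-\tfrac12\big)_+ .
\end{equation}
The \emph{maximal current phase}, together with its boundary, is $a=b=0$. The \emph{high density phase} is $b>a$, the \emph{low density phase} is $a>b$, and the \emph{coexistence line} is $a=b>0$. These cases exhaust all parameters.

The first result gives the KPZ dynamic exponent $3/2$, with no logarithmic correction.

\begin{theorem}\label{thm:mc}
Assume $a=b=0$. There are $C,c>0$ such that, for all large $N$ and all $t\ge0$,
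\[
d_N(t)\le C\exp\big(-ct/N^{3/2}\big).
\]
Moreover, for every $\eps\in(0,1)$ we have $\tmix^N(\eps)\asymp N^{3/2}$.
\end{theorem}

When one reservoir dominates, we identify the leading constant.

\begin{theorem}\label{thm:cutoff}
Assume $a\ne b$. For every $\eps\in(0,1)$,
\[
\lim_{N\to\infty}\frac{\tmix^N(\eps)}{N}=\frac{2\max(a,b)}{(1-q)\,|a^2-b^2|}.
\]
In particular, there is cutoff.
\end{theorem}

This constant diverges on the remaining line, where the time scale changes again.

\begin{theorem}\label{thm:coex}
Assume $a=b>0$. For every $\eps\in(0,1)$ we have $\tmix^N(\eps)\asymp N^2$. There is no cutoff.
\end{theorem}

In each case the upper bound holds for the time at which all initial conditions have merged under the basic coupling. This also controls the spectrum.

\begin{corollary}\label{co:gap}
There is $c>0$ such that, for large $N$, every nonzero eigenvalue $\lambda$ of the generator satisfies $\operatorname{Re}\lambda\le-cN^{-3/2}$ if $a=b=0$, and $\operatorname{Re}\lambda\le-cN^{-2}$ if $a=b>0$.
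\end{corollary}

\subsection{Context}
Kardar \cite{Kar85} predicted that a directed polymer in a random medium binds to a wall only if the attraction exceeds a threshold. For the half-space KPZ equation at stationarity, Gu and Tao \cite{GT24} quantified both sides of this transition. The growth rate is quadratic in the attraction. The height variance is linear in time in the bound phase, and of order $t^{2/3}$ in the critical window. They also raised the question of convergence to stationarity from a droplet \cite[Section 1.2]{GT24}. For half-space last passage percolation, convergence to stationarity and the scaling limit have since been treated in \cite{DSY26,DZ26}.

With two walls, the approach to stationarity has a definite time scale, and the depinning picture predicts it. The numbers $a$ and $b$ play the role of the attractions of the walls, and the limiting current $j_*-(1-q)\max(a,b)^2$ is the analogue of the quadratic growth rate. If neither wall binds, a polymer crosses the interval in time $N^{3/2}$. If one wall binds more strongly, the polymer moves there in time of order $N$. If both bind equally, a diffusive fluctuation has to overcome a barrier of order $N$, which takes time $N^2$. The spectral gaps computed by Bethe ansatz in \cite{dGE06} agree with the first and last of these predictions.

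The rigorous study of these time scales was started by Gantert, Nestoridi and Schmid \cite{GNS23}. They proved that the mixing time has order $N$ in the high and low density phases. They conjectured cutoff in those phases, and the order $N^{3/2}$ in the maximal current phase. For the totally asymmetric process, $q=\gamma=\delta=0$, the order $N^{3/2}$ is due to Schmid \cite{Sch23} and Schmid and Sly \cite{SS22}. Cutoff and the order $N^2$ are due to Elboim and Schmid \cite{ES24}. These works use an exact representation by last passage percolation, which is not available when $q>0$. For $q>0$, Ferrari and Schmid \cite{FS25} obtained the order $N^{3/2}$ at the triple point $\rho_L=\rho_R=\frac12$, where $\mu_N$ is a product measure, and they also treated weak asymmetry. To my knowledge, Theorem \ref{thm:mc} away from the triple point, and Theorems \ref{thm:cutoff} and \ref{thm:coex}, were open for $q>0$. Cutoff for the closed system was proved in \cite{LL19}.

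\subsubsection{Ordering of discrepancies}
The replacement for last passage percolation is Lemma \ref{le:min}: the dynamics almost commutes with taking the minimum of two height functions, and it commutes exactly at points where they are far apart. The label process in its proof is in the spirit of Bal\'azs and Sepp\"al\"ainen \cite{BS10}, and a statement of this kind on the line appears in the work of Aggarwal, Corwin and Hegde \cite{ACH24}. The version here allows the two functions to have different reservoirs.

\subsubsection{Bound phases}
For Theorems \ref{thm:cutoff} and \ref{thm:coex} we compare different boundary parameters, as is done for the polymer in \cite[Section 7]{GT24}. A slightly faster right reservoir injects discrepancies, and these push any older discrepancy out on the left. This mechanism was used in \cite{GNS23,FS25}. We apply it to one old particle at a time, and reach the sharp constant by proving relaxation on the scale $N$ uniformly in the initial condition. On the coexistence line we add a change of measure for one boundary clock.

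\subsubsection{Maximal current phase}
Here we do not use injection at the boundary. We show instead that a deep and narrow well in the height function eventually determines the whole configuration, and that it erases its own microscopic shape exactly. The latter follows from the color-position symmetry and an ASEP version of the local stationarity of \cite{BBS21}. A deep well has small probability. It can still be used because the number of discrepancies never increases, so the errors it has to beat can be made arbitrarily rare by waiting.

\begin{remark}
It is also expected that there is no cutoff in the maximal current phase. This is not proved here. The asymmetry is fixed throughout, so the KPZ equation itself is not covered.
\end{remark}

\subsubsection{Organization of the paper}
Section \ref{se:prelim} sets up the coupling, states the published results that we use, and proves two lemmas on discrepancies. Theorems \ref{thm:cutoff} and \ref{thm:coex} are proved in Sections \ref{se:cutoff} and \ref{se:coex}. Section \ref{se:height} contains height estimates on the KPZ scale, which are used in Section \ref{se:mc} to prove Theorem \ref{thm:mc} and Corollary \ref{co:gap}. Two routine estimates are proved in Appendix \ref{ap:aux}.

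\subsection{Notations}
\begin{enumerate}
\item Constants $C,c>0$ may change from line to line. They may depend on the rates, but not on $N$. The relation $\asymp$ holds for large $N$, with constants that may also depend on $\eps$.
\item For random variables, $o(N)$ and $O(\sqrt N)$ are meant in probability. An event holds \emph{with high probability} if its probability tends to one as $N\to\infty$.
\item Spatial intervals are intervals of integers. We omit integer parts.
\end{enumerate}

\section{Preliminaries}\label{se:prelim}

\subsection{Heights and the basic coupling}
Bond $x\in[0,N]$ joins sites $x$ and $x+1$. A \emph{height function} of a configuration $\eta$ is a function $h$ on the bonds with
\[
h(x-1)-h(x)=\eta(x)-\tfrac12 .
\]
A particle crossing bond $x$ to the right raises $h(x)$ by one, and a particle crossing to the left lowers it by one. We call the resulting process $h_t$ a \emph{solution}. Its \emph{mass} is
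\[
M(h)=h(0)-h(N)=\sum_x\big(\eta(x)-\tfrac12\big).
\]

Each bond carries a Poisson clock for each direction, and all solutions use the same clocks. Solutions on $\Z$ share the clocks of the bonds $1,\dots,N-1$. We sometimes change $\alpha$ and $\beta$, but keep $\gamma$ and $\delta$; a slower clock is then a thinning of a faster one. Unless stated otherwise, a solution has the original rates.

Two height functions are \emph{compatible} if their difference is integer valued. This can always be arranged by adding a constant in $[0,1)$, and we ignore the resulting bounded errors.

The \emph{wedge} $w_y(x)=|x-y|/2$ corresponds to the configuration that is full up to site $y$ and empty afterwards. Let $g^y_t$ be the solution started from $w_y$, and let $\hg^y_t$ be the corresponding solution on $\Z$. Every height function satisfies $h\le h(y)+w_y$. For an interval $I$, let $h^I$ be the highest height function that equals $h$ on $I$. Its configuration is full to the left of $I$ and empty to the right.

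Let $h,h'$ be compatible solutions with rates $(\alpha,\beta)$ and $(\alpha',\beta')$, and configurations $\eta,\eta'$. The following standard properties are checked one clock at a time. They also hold on $\Z$, with no condition on the rates.
\begin{itemize}
\item[(P1)] If $\alpha\le\alpha'$, $\beta\le\beta'$ and $h_0\le h'_0$, then $h_t\le h'_t$.
\item[(P2)] If $\alpha\le\alpha'$, $\beta\ge\beta'$ and $\eta_0\le\eta'_0$, then $\eta_t\le\eta'_t$.
\item[(P3)] Call a site positive if $\eta>\eta'$ there, and negative if $\eta<\eta'$. Suppose $\alpha\ge\alpha'$ and $\beta\ge\beta'$. If initially all positive sites lie to the left of all negative sites, then this remains true.
\end{itemize}
For (P3), note that opposite signs annihilate instead of crossing, that positive sites are created only at site $1$, and that negative sites are created only at site $N$. The initial assumption in (P3) holds whenever $h_0$ is a wedge.

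A \emph{discrepancy} is a site where two configurations differ. The solutions $g^0$ and $g^N$ start from the empty and the full configuration. Let
\[
Z_t=M(g^N_t)-M(g^0_t)
\]
be the number of their discrepancies. By (P2), any two solutions have at most $Z_t$ discrepancies at time $t$, so their difference has oscillation at most $Z_t$. The process $Z_t$ is nonincreasing. Restarting the two extreme solutions at the times $T,2T,\dots$ gives
\begin{equation}\label{eq:Z}
d_N(t)\le\Prob(Z_t>0),\qquad \Prob(Z_{kT}>z)\le\Prob(Z_T>z)^k\quad(z\ge0).
\end{equation}

\subsection{Stationary states}
With the rates $\alpha(\rho)$ and $\beta(\rho)$, the Bernoulli($\rho$) product measure is stationary. Let $S^\rho_t$ be the corresponding stationary solution. At each time it is a random walk in $x$ with drift $\frac12-\rho$, and $\Expe[S^\rho_t(x)-S^\rho_0(x)]=j(\rho)t$.

\begin{lemma}\label{le:var}
For $x\in\{0,N\}$, and uniformly for $\rho$ in compact subsets of $(0,1)$,
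\[
\Expe\sup_{s\le t}\big|S^\rho_s(x)-S^\rho_0(x)-j(\rho)s\big|^2\le Ct .
\]
\end{lemma}

The proof is in Appendix \ref{ap:aux}. We use two published facts about $\mu_N$.
\begin{itemize}
\item[(S1)] For all rates, the mean stationary current converges to $j_*-(1-q)\max(a,b)^2$ as $N\to\infty$ \cite{USW04}.
\item[(S2)] If $a=b=0$, then under $\mu_N$ the process $N^{-1/2}(h(0)-h(xN))$, $x\in[0,1]$, converges in finite dimensional distributions to $(B+X)/\sqrt8$. Here $B$ is a Brownian motion and $X$ is an independent continuous process with $X_0=0$. This is due to Bryc and Wang \cite{BW19}, where $X$ is a Brownian excursion, a meander, or a reversed meander. At the triple point it is the central limit theorem.
\end{itemize}

\subsection{ASEP on the line}
We use three published facts about ASEP on $\Z$.
\begin{itemize}
\item[(L1)] For each $\theta<1$ there are $C,c>0$ such that, for $t\ge1$, $|z|\le\theta(1-q)t$ and $\lambda\ge0$,
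\[
\Prob\Big(\Big|\hg^0_t(z)-j_*t-\frac{z^2}{4(1-q)t}\Big|\ge\lambda t^{1/3}\Big)\le Ce^{-\lambda^c}.
\]
This is a weak form of \cite[Proposition 3.4]{ACG23}.
\item[(L2)] Let $x<x'$ and $y<y'$. The number of discrepancies between $\hg^y_t$ and $\hg^{y'}_t$ in $(x,x']$ has the same law as the number between $\hg^x_t$ and $\hg^{x'}_t$ in $(y,y']$. This is the color-position symmetry \cite{AAV11,BB21}.
\item[(L3)] For $0<\rho<\rho'<1$ there is a stationary coupled pair $\xi\le\xi'$ with Bernoulli($\rho$) and Bernoulli($\rho'$) marginals, described by a stationary queue read along $\Z$ \cite{Mar20}. At each site there is an arrival with probability $\rho$ and, independently, a service with probability $\rho'$. A service produces a departure, except that it is unused with probability $q^k$ if there is no arrival at that site and $k$ customers are waiting. The discrepancies of $\xi$ and $\xi'$ are the unused services.
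\end{itemize}
The queue length in (L3) is a birth and death chain. Its stationary weights are proportional to $\vartheta^k/\prod_{i\le k}(1-q^i)$, where $\vartheta=\rho(1-\rho')/(\rho'(1-\rho))$. Hence each value has probability at most $C(1-\vartheta)$.

\subsection{Ordering of discrepancies}

\begin{lemma}\label{le:min}
Let $h,h'$ be compatible solutions with $\eta_0\le\eta'_0$. Assume either that they live on $[0,N]$, with $\alpha\le\alpha'$ and $\beta\ge\beta'$, or that they live on $\Z$ and have finitely many discrepancies. Put $D=h-h'$, which is nondecreasing in $x$. Let $m$ be the solution started from $h_0\wedge h'_0$, with rates $(\alpha,\beta')$ in the first case.

For $T,\ell\ge1$, the following holds outside an event of probability at most $CTe^{-c\ell}$. Suppose that $\max_{t\le T}D_t(0)\le-\ell$ if $\alpha\ne\alpha'$, and that $\min_{t\le T}D_t(N)\ge\ell$ if $\beta\ne\beta'$. Then for all $x$,
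\[
|m_T(x)-h_T(x)\wedge h'_T(x)|\le\ell,\qquad\text{and}\qquad
m_T(x)=h_T(x)\wedge h'_T(x)\ \text{ if }|D_T(x)|\ge\ell .
\]
\end{lemma}

\begin{proof}
By (P2), the configuration of $m$ lies between $\eta$ and $\eta'$. Give the label $D_t(x)$ to a discrepancy at site $x$. The labels present are consecutive integers, and each discrepancy keeps its label as it moves. A clock on a bond between two discrepancies does not affect $(h,h')$. Therefore, given the trajectory of $(h,h')$, the rings of such clocks are still Poisson.

Define $\chi(t)\in\{0,1\}^\Z$ by $\chi_k(0)=\mathbf 1_{k\ge1}$ and the following rule. While the labels $k$ and $k+1$ occupy neighboring sites, $(\chi_k,\chi_{k+1})$ performs the exclusion moves dictated by the clocks between them. Labels that are absent do not move.

The states of $\chi$ correspond to integer partitions $\nu$, and the initial state is the empty partition. A right move removes a box and a left move adds one. Each bond is reversible for the probability measure proportional to $q^{|\nu|}$, and the moves preserve inclusion of partitions. Hence, given $(h,h')$, the state at any time is dominated by this measure. Since the number of partitions of $n$ is $e^{O(\sqrt n)}$, we get $\Prob(|\nu_t|\ge\ell-1)\le Ce^{-c\ell}$.

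Take $\ell$ to be an integer. The first change of a value $\chi_k$ with $|k|\ge\ell$ happens at one of two label bonds, from a state with $|\nu|\ge\ell-1$. So with probability at least $1-CTe^{-c\ell}$,
\begin{equation}\label{eq:ground}
\chi_k(t)=\mathbf 1_{k\ge1}\qquad\text{for all }|k|\ge\ell\text{ and }t\le T.
\end{equation}

We claim that, under \eqref{eq:ground} and the assumptions on $D$, the discrepancy with label $k$ is occupied in $m$ exactly when $\chi_k=1$, and
\begin{equation}\label{eq:mformula}
m_t(x)=h_t(x)-\#\{k\le D_t(x):\chi_k(t)=1\}.
\end{equation}
This is true at time zero. It is preserved by the moves of $\chi$. It is also preserved when label $k$ crosses a bond or is absorbed by a reservoir, because $m$ then follows $h'$ if $\chi_k=1$ and follows $h$ if $\chi_k=0$. A discrepancy created at site $1$ is empty in $m$ and has a label at most $-\ell$. One created at site $N$ is occupied in $m$ and has a label at least $\ell$. Both agree with \eqref{eq:ground}, which proves the claim.

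The count in \eqref{eq:mformula} is $0$ if $D_t(x)\le-\ell$, equals $D_t(x)$ if $D_t(x)\ge\ell$, and lies in $[0,\ell]$ otherwise. The lemma follows.
\end{proof}

The second lemma turns a difference of currents into coalescence.

\begin{lemma}\label{le:flush}
Let $\tilde g^y$ be the solution started from $w_y$ with rates $(\alpha,\tilde\beta)$, where $\tilde\beta\ge\beta$. For every integer $\ell\ge1$,
\[
\Prob(Z_T=0)\ge\Prob\Big(\min_{0\le y<N}\big[\tilde g^y_T(0)-g^y_T(0)\big]\ge\ell\Big)-Nq^\ell .
\]
\end{lemma}

\begin{proof}
Fix $y$. The configurations of $\tilde g^y$, $g^y$ and $g^{y+1}$ are ordered. The last two differ at a single site $Q_t$ until this discrepancy is absorbed.

Label the discrepancies between $\tilde g^y$ and $g^{y+1}$ by $1,2,\dots$ from left to right, counting also those already absorbed on the left. Initially $Q$ is the only one, and new ones are created at site $N$. Condition on the trajectory of $(\tilde g^y,g^{y+1})$. Until $Q$ is absorbed, its label is a walk started from $1$. This walk steps down at rate $1$ and up at rate $q$, whenever the two labels involved occupy neighboring sites. Continue it by the same rule after absorption. Each allowed move is reversible for the law $(1-q)q^{k-1}$, $k\ge1$, and the walk starts from the minimal state. So it exceeds $\ell$ at time $T$ with probability at most $q^\ell$.

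The quantity $\tilde g^y_T(0)-g^y_T(0)$ counts the discrepancies between $\tilde g^y$ and $g^y$ that were absorbed on the left. If it is at least $\ell$ and $Q$ is still present, then the label of $Q$ exceeds $\ell$. A union bound over $y$ completes the proof.
\end{proof}

\section{Cutoff: proof of Theorem \ref{thm:cutoff}}\label{se:cutoff}

By particle-hole symmetry combined with reflection, we may assume $b>a$. Put
\[
l=\tfrac12-a,\qquad r=\tfrac12+b,\qquad t_1=\frac{N}{2(1-q)b},\qquad \tau_*=\frac{2b}{j(l)-j(r)} .
\]
Then $\alpha\ge\alpha(l)$, $\beta=\beta(r)$ and $1-r<l$. The number $\tau_*$ is the constant in the theorem, and $\tau_*N\ge4t_1$. All times in this section are of order at most $N$.

\begin{lemma}\label{le:macro}
Every solution satisfies
\begin{align}
h_{s+t}(0)-h_s(0)&\le j(l)t+o(N),\label{eq:U1}\\
h_{s+t}(N)-h_s(N)&\le j(r)t+o(N),\label{eq:U2}\\
\max\{h_{s+t_1}(N)-h_s(0),\,h_{s+t_1}(0)-h_s(N)\}&\le j(r)t_1+bN+o(N).\label{eq:U3}
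\end{align}
The bound \eqref{eq:U1} holds uniformly in $t$, and for any right reservoir.
\end{lemma}

\begin{proof}
Fix $n$. Consider the system on the first $n$ sites in which site $n$ is emptied by the right clock of bond $n$, and is never filled from the right. Started from $h_s$, its height dominates $h$ on $[0,n]$. By the ergodic theorem, its height at $0$ grows at its stationary current. This current tends to $j(l)$ as $n\to\infty$, by (S1). That proves \eqref{eq:U1}. Uniformity in $t$ follows by using a fine grid of times and counting the rings between them. The proof of \eqref{eq:U2} is the same.

For \eqref{eq:U3}, move from $\eps N$ to $(1-\eps)N$ at the constant speed $N/t_1=2b(1-q)<1-q$, in steps of duration at most $\eps N/10$. At the beginning of each step, bound $h$ by a wedge. With high probability no chain of rings connects the boundary to the endpoint of the step, so (L1) applies. The total increase is at most
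\[
j_*t_1+\frac{N^2}{4(1-q)t_1}+C\eps N+o(N)=j(r)t_1+bN+C\eps N+o(N).
\]
The two boundary layers contribute at most $\eps N$. Let $\eps\to0$. The other direction is the same.
\end{proof}

Let $h^{\rm st}$ be a solution started from $\mu_N$. By (S1), its increment at $N$ over a time $t$ has mean $j(r)t+o(N)$. This increment divided by $N$ is uniformly integrable, and it obeys \eqref{eq:U2}. Therefore
\begin{equation}\label{eq:statcur}
h^{\rm st}_{s+t}(N)-h^{\rm st}_s(N)=j(r)t+o(N).
\end{equation}

\begin{proposition}\label{pr:relax}
For $\tau_*/2\le\tau<\tau_*$,
\begin{equation}\label{eq:bottom}
M(g^0_{\tau N})=\big((j(l)-j(r))\tau-b\big)N+o(N).
\end{equation}
For $\tau\ge\tau_*$, both $M(g^0_{\tau N})$ and $M(g^N_{\tau N})$ equal $bN+o(N)$.
\end{proposition}

\begin{proof}
Let $T=\tau N$ with $\tau_*/2\le\tau<\tau_*$. Lemma \ref{le:macro} gives
\begin{equation}\label{eq:botup}
g^0_T(0)\le j(l)T+o(N),\qquad g^0_T(N)\le j(r)T+bN+o(N).
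\end{equation}

For the matching lower bounds, let $h$ start from $w_0$ with rates $(\alpha(l),\beta(1-r))$. By (P1), it dominates both $S^l$ and $S^{1-r}$, when these are normalized to vanish at the origin at time zero. So by Lemma \ref{le:var} and \eqref{eq:U1}, uniformly in $t\le T$,
\[
h_t(0)=j(l)t+o(N),\qquad h_t(N)\ge j(r)t+bN-o(N).
\]
Take $\eps>0$ with $(j(l)-j(r))\tau\le2b-2\eps$. Let $h'=S^r$, normalized by $h'_0(0)=(2b-\eps)N$. Uniformly in $t\le T$,
\[
h'_t(0)=j(r)t+(2b-\eps)N+o(N),\qquad h'_t(N)=j(r)t+(b-\eps)N+o(N).
\]
Thus, with high probability, $D=h-h'$ satisfies $D_t(0)\le-\eps N/2$ and $D_t(N)\ge\eps N/2$ for all $t\le T$. Lemma \ref{le:min} with $\ell=\sqrt N$ gives $m_T(0)=h_T(0)$ and $m_T(N)=h'_T(N)$. The solution $m$ has rates $(\alpha(l),\beta)$ and starts below $w_0$, so $g^0\ge m$. Letting $\eps\to0$ shows that both bounds in \eqref{eq:botup} are equalities. This proves \eqref{eq:bottom}.

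The mass of the process started empty is stochastically increasing in time. Letting $\tau\uparrow\tau_*$ in \eqref{eq:bottom}, we get $M(g^0_t)\ge bN-o(N)$ for $t\ge\tau_*N$.

Next, $w_N\ge h_0^{\rm st}-h_0^{\rm st}(N)$, so \eqref{eq:statcur} gives $g^N_t(N)\ge j(r)t-o(N)$. For $t\ge t_1$, the bounds \eqref{eq:U2} and \eqref{eq:U3} give $g^N_t(0)\le j(r)t+bN+o(N)$. Hence $M(g^N_t)\le bN+o(N)$. Since $M(g^0_t)\le M(g^N_t)$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cutoff}]
The mass of $h^{\rm st}$ lies between those of $g^0$ and $g^N$, so it equals $bN+o(N)$. For $\tau<\tau_*$, the constant in \eqref{eq:bottom} is smaller than $b$. Hence $d_N(\tau N)\to1$.

Now let $\tau>\tau_*$ and $\eps>0$. By Proposition \ref{pr:relax}, $Z_{\tau N}=o(N)$. By (P1), after time $\tau N$ the increments of any two solutions differ by at most $Z_{\tau N}$. The mass of $h^{\rm st}$ changes by $o(N)$, so \eqref{eq:statcur} also holds at the bond $0$. Therefore, simultaneously for all $y$,
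\begin{equation}\label{eq:allcur}
g^y_{(\tau+\eps)N}(0)-g^y_{\tau N}(0)=j(r)\eps N+o(N).
\end{equation}

Choose $r'<r$ so close to $r$ that the system with $\tilde\beta=\beta(r')$ is in the high density phase and its own constant $\tau_*$ is smaller than $\tau$. Then \eqref{eq:allcur} holds for $\tilde g^y$ with $j(r')$ in place of $j(r)$, and $j(r')>j(r)$. Also $\tilde g^y\ge g^y$ by (P1). Consequently
\[
\min_y\big[\tilde g^y_{(\tau+\eps)N}(0)-g^y_{(\tau+\eps)N}(0)\big]\ge(j(r')-j(r))\eps N-o(N).
\]
Lemma \ref{le:flush} with $\ell=\sqrt N$ shows that $Z_{(\tau+\eps)N}=0$ with high probability. By \eqref{eq:Z}, $d_N((\tau+\eps)N)\to0$.
\end{proof}

\section{Shock diffusion: proof of Theorem \ref{thm:coex}}\label{se:coex}

Here $l=\frac12-b$ and $r=\frac12+b$. We have $\alpha=\alpha(l)$, $\beta=\beta(r)$ and $j(l)=j(r)$. Let $T=\kappa N^2$.

Fix $\theta\in(0,1)$. Couple $S^l$ and $S^r$ so that their configurations are ordered, and normalize both to vanish at $\theta N$ at time zero. Let $m$ be the solution started from $S^l_0\wedge S^r_0$. Its rates $(\alpha(l),\beta(r))$ are the original ones.

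Let $\eps>0$ be small compared with $b\min(\theta,1-\theta)$. By Lemma \ref{le:var}, with probability at least $1-C\kappa\eps^{-2}-o(1)$, the quantities $S^l_t(x)-j(r)t$ and $S^r_t(x)-j(r)t$ stay within $\eps N$ of their means for $x\in\{0,N\}$ and all $t\le T$. On this event, $S^l-S^r$ stays below $-cN$ at $0$ and above $cN$ at $N$. By Lemma \ref{le:min}, $m_T(0)=S^l_T(0)$ and $m_T(N)=S^r_T(N)$. Thus, with probability at least $1-C\kappa\eps^{-2}-o(1)$,
\begin{equation}\label{eq:shock}
|M(m_T)-b(1-2\theta)N|\le2\eps N,\qquad m_T(0)-m_0(0)\ge j(r)T-N.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:coex}]
Fix $n$ and take $\theta_i=i/(n+1)$ for $1\le i\le n$. For small $\eps$, the $n$ ranges for the mass in \eqref{eq:shock} are disjoint. So one of them has $\mu_N$-probability at most $1/n$. For small $\kappa$, the corresponding solution lies in this range with probability at least $1-1/n$. Hence $d_N(\kappa N^2)\ge1-2/n$, which gives the lower bound.

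For the upper bound, let $\kappa$ be any sufficiently small number. Two height functions that agree at $0$ differ by at most $N$. By (P1) and \eqref{eq:shock} with $\theta=\frac12$, with probability at least $3/4$ all solutions satisfy
\[
h_T(0)-h_0(0)\ge j(r)T-2N.
\]
Let $r'=r+K/N$ with $K=3/((1-q)b\kappa)$. Consider the slower system with rates $(\alpha,\beta(r'))$. Its heights are dominated by translates of $S^{r'}$. By Lemma \ref{le:var}, with probability at least $3/4$ all its solutions satisfy
\[
h_T(0)-h_0(0)\le j(r')T+2N\le j(r)T-4N.
\]
Apply Lemma \ref{le:flush} to the slower system, with $\tilde\beta=\beta$. It shows that the slower system has $Z_T=0$ with probability at least $1/3$ for large $N$.

The two systems differ only in the rate of one Poisson clock. The second moment of the likelihood ratio on $[0,T]$ is
\[
\exp\big(T(\beta-\beta(r'))^2/\beta\big)\le\exp(C\kappa K^2).
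\]
By the Cauchy--Schwarz inequality, the original system satisfies
\begin{equation}\label{eq:coexpos}
\Prob(Z_{\kappa N^2}=0)\ge c(\kappa)>0
\end{equation}
for all large $N$. The upper bound follows from \eqref{eq:Z}.

Finally, \eqref{eq:coexpos} gives $\tmix^N(1-c(\kappa))\le\kappa N^2$ for every small $\kappa$, while $\tmix^N(1/2)\ge cN^2$. This rules out cutoff.
\end{proof}

\section{Height estimates}\label{se:height}

In this section we transfer (L1) to the open system, up to times of order $N^{3/2}$. For a process $X$ on $[0,T]$, write
\[
U_T(X)=\sup_{0\le s\le t\le T}\big[X_t-X_s-j_*(t-s)\big].
\]

\begin{lemma}\label{le:chain}
Suppose that $X$ increases only by unit jumps at the rings of a clock of rate one. Suppose also that $\Prob(X_{s+u}-X_s-j_*u\ge\lambda u^{1/3})\le Ce^{-\lambda^c}$ whenever $u\ge1$ and $[s,s+u]\subset[0,T]$. Then, for $T\ge1$,
\[
\Prob\big(U_T(X)\ge\lambda T^{1/3}\big)\le C'e^{-\lambda^{c'}},
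\]
where $C',c'$ depend only on $C,c$.
\end{lemma}

The proof is in Appendix \ref{ap:aux}. By (L1) and comparison with a wedge, the lemma applies to the height at a fixed bond of any solution on $\Z$. It also gives lower bounds, since
\begin{equation}\label{eq:back}
X_t-j_*t\ge X_T-j_*T-U_T(X)\qquad(t\le T).
\end{equation}

\subsection{Locality}
The next lemma gives a condition under which a boundary has no effect at all on the height at a distant point.

\begin{lemma}\label{le:local}
Let $e_-<y<e_+$. Let $h$ be an adapted height process on $[e_-,e_+]$ with $h_0=w_y$. Assume that it follows the clocks of the bonds strictly between $e_-$ and $e_+$, and that $h(e_\pm)$ moves only when a clock of the bond $e_\pm$ rings.

For $T,\ell\ge1$, outside an event of probability at most $CT^2e^{-c\ell}$, we have $h_T(x)=\hg^y_T(x)$ for every $x\in[e_-,e_+]$ such that
\begin{equation}\label{eq:loccond}
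\hg^e_T(x)-\hg^y_T(x)\ge\sup_{t\le T}\big[\hg^e_t(e)-h_t(e)\big]+6\ell\qquad\text{for }e=e_-\text{ and }e=e_+ .
\end{equation}
\end{lemma}

\begin{proof}
Let $h^{(s)}$ be the solution on $\Z$ started at time $s$ from the highest extension of $h_s$. Then $h^{(0)}_T=\hg^y_T$ and $h^{(T)}_T(x)=h_T(x)$. The function $s\mapsto h^{(s)}_T(x)$ can change only when a clock of $e_-$ or $e_+$ rings. We show by induction over these rings that it keeps the value $v=\hg^y_T(x)$.

Consider a ring at $e=e_-$ at time $s$; the other case is symmetric. Let $A$ and $B$ be the solutions $h^{(s-)}$ and $h^{(s)}$, regarded from time $s$ on. They agree on $[e+1,\infty)$ at time $s$. Let $R$ be the solution started from the highest extension of this common part. Let $A'$ and $B'$ start from the highest extensions of their restrictions to $(-\infty,e]$. Then
\[
A_s=A'_s\wedge R_s,\qquad B_s=B'_s\wedge R_s,
\]
and Lemma \ref{le:min} applies to both pairs.

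Both $A'_s$ and $B'_s$ are at least $h_s(e)-1+w_e$, while $\hg^e_s\le\hg^e_s(e)+w_e$. By (P1) and \eqref{eq:loccond},
\[
A'_T(x)\wedge B'_T(x)\ge h_s(e)-\hg^e_s(e)+\hg^e_T(x)-2\ge v+2\ell .
\]
By induction, $A_T(x)=v$. The first conclusion of Lemma \ref{le:min} now gives $R_T(x)\le v+\ell$. Its second conclusion, applied to both pairs, gives $A_T(x)=R_T(x)=B_T(x)$.

The rings occur at stopping times, and their expected number is at most $4T$. Summing the exceptional probabilities in Lemma \ref{le:min} proves the bound.
\end{proof}

\subsection{Upper bounds}

\begin{proposition}\label{pr:upper}
Let $h$ be a solution on $[0,N]$ with any boundary rates, and let $u\ge1$. Suppose that $x$ and $y$ are at distance at least $u^{2/3}$ from $\{0,N\}$, and that $|x-y|\le u^{2/3}$. Then
\begin{equation}\label{eq:W}
\Prob\big(h_{s+u}(x)-h_s(y)-j_*u\ge\lambda u^{1/3}\big)\le Ce^{-\lambda^c}.
\end{equation}
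Consequently, with $T_0=2N^{3/2}$, for all $x,y\in[0,N]$ and $T\in[T_0,2T_0]$,
\begin{equation}\label{eq:mean}
\Expe\,g^y_T(x)\le j_*T+C\sqrt N .
\end{equation}
\end{proposition}

\begin{proof}
We first treat one step of duration $v\ge1$. Let $K$ be large, and let $d=Kv^{2/3}$ satisfy $d\le(1-q)v/4$. Put $e_\pm=y\pm d$. Let $\bar h$ start from $w_y$ on $[e_-,e_+]$. Particles enter at the rings of the right clock of $e_-$, leave at the rings of the right clock of $e_+$, and never cross these two bonds to the left. Then $\bar h$ dominates every solution that starts below it. In particular, $\bar h\ge\hg^y$.

By \eqref{eq:back}, for $e=e_\pm$,
\[
\sup_{t\le v}\big[\hg^e_t(e)-\bar h_t(e)\big]\le U_v(\hg^e(e))+U_v(\hg^y(e))+\big(j_*v-\hg^y_v(e)\big).
\]
Let $\ell=K^2v^{1/3}/100$ and $|x-y|\le d/10$. By (L1) and Lemma \ref{le:chain}, outside an event of probability $Ce^{-K^c}$, each of these three terms is at most $\ell$, and
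\[
\hg^e_v(x)-\hg^y_v(x)\ge\frac{(0.9^2-0.1^2)d^2}{4v}-2\ell=18\ell .
\]
Lemma \ref{le:local} therefore gives
\begin{equation}\label{eq:piece}
\Prob\big(\bar h_v(x)\ne\hg^y_v(x)\big)\le Ce^{-K^c}.
\end{equation}

Now let $n$ be a large integer with $n\le c\sqrt u$. Split the segment from $(s,y)$ to $(s+u,x)$ into $n$ steps of duration $v=u/n$, and take $K=n^{1/3}$. Then $d=u^{2/3}n^{-1/3}$, so the conditions above hold and the intervals $[e_-,e_+]$ lie inside $(0,N)$. At the beginning of each step, bound $h$ by a wedge. By \eqref{eq:piece} and (L1), outside an event of probability $Cne^{-n^c}$, each step increases the height by at most
\[
j_*v+C\frac{(u^{2/3}/n+1)^2}{v}+\tfrac12n^{1/3}v^{1/3}.
\]
The sum is at most $j_*u+nu^{1/3}$. This proves \eqref{eq:W} for $\lambda\le c\sqrt u$. After decreasing the exponent, the same bound covers $\lambda\le u$. For $\lambda>u$, or for bounded $u$, bound $h_{s+u}(x)-h_s(y)$ by $|x-y|/2$ plus the number of rings at $x$.

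For \eqref{eq:mean}, go from $y$ to $N/2$ in steps that at most double the distance $d$ to the boundary, each of duration $d^{3/2}$. If $y\in\{0,N\}$, first move by one site, at a cost of $\frac12$. Go from $N/2$ to $x$ by such steps in reverse order. These steps take a total time of at most $1.1N^{3/2}$. Spend the remaining time at $N/2$, in a bounded number of steps. By \eqref{eq:W}, a step at distance $d$ has mean excess at most $C\sqrt d$. These bounds sum to at most $C\sqrt N$.
\end{proof}

\subsection{Spreading of a wedge}
From now on $a=b=0$. Thus $\alpha\ge\alpha(\frac12)$ and $\beta\ge\beta(\frac12)$. Write $S=S^{1/2}$, with $S_0(0)=0$. By (P1), for any constant $z$,
\begin{equation}\label{eq:barrier}
h_0\ge z\quad\Longrightarrow\quad h_t\ge z+S_t-\max S_0,
\qquad\text{and}\qquad \Expe\max S_0\le C\sqrt N .
\end{equation}
We say that $h$ has a \emph{$K$-well} in $I=[y,y']$ if
\[
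h(x)\ge\min_Ih+K\sqrt N\qquad\text{for all }x\le y\text{ and all }x\ge y'.
\]
Let $J=[x_-,x_+]=[0.45N,0.55N]$.

\begin{lemma}\label{le:spread}
Let $T=\kappa N^{3/2}$ and $|y-N/2|\le N/100$. There is $c>0$ such that the following holds with probability tending to one, uniformly in $y$, as $N\to\infty$ and then $\kappa\to0$. We have $g^y_T=\hg^y_T$ on $J$, and
\[
g^y_T(x)\ge g^y_T(N/2)+c\sqrt N/\kappa\qquad\text{for all }x\le x_-\text{ and all }x\ge x_+ .
\]
\end{lemma}

\begin{proof}
The bounds $O(\sqrt N)$ in this proof are uniform in small $\kappa$. Let $e_-=N/4$ and $e_+=3N/4$, and let $e$ be either of them.

The variable $S_T(e)-S_0(e)-j_*T$ has mean zero, and its upper tail is controlled by \eqref{eq:W}. So it is $O(\sqrt N)$. By \eqref{eq:W} and Lemma \ref{le:chain}, $U_T(S(e))=O(\sqrt N)$. Together with \eqref{eq:back} and \eqref{eq:barrier}, this gives
\[
\sup_{t\le T}\big[\hg^e_t(e)-g^y_t(e)\big]\le O(\sqrt N).
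\]
By (P2), the function $\hg^e_T-\hg^y_T$ is monotone. By (L1), it is at least $c\sqrt N/\kappa-O(\sqrt N)$ at both endpoints of $J$. Lemma \ref{le:local} with $\ell=\sqrt N$ shows that $g^y_T=\hg^y_T$ on $J$. Using (L1) again,
\[
g^y_T(x_\pm)-g^y_T(N/2)\ge c\sqrt N/\kappa-O(\sqrt N).
\]

The oscillation of $S_T$ is $O(\sqrt N)$. So $g^y_T$ has fewer particles than $S_T$ in $(N/2,x_+]$, and there is a negative site in this interval. By (P3), there is no positive site to the right of $x_+$. Hence, for $x\ge x_+$,
\[
g^y_T(x)-g^y_T(x_+)\ge S_T(x)-S_T(x_+)\ge-O(\sqrt N).
\]
The left side is symmetric.
\end{proof}

\section{Maximal current phase: proof of Theorem \ref{thm:mc}}\label{se:mc}

We show in turn that a deep well determines the future, that a narrow well leaves no trace of its shape, and that such wells occur under $\mu_N$. For $\sigma\in(0,1/100)$, let $I_\sigma=[(\frac12-\sigma)N,(\frac12+\sigma)N]$.

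\subsection{Deep wells}

\begin{lemma}\label{le:well}
There is $K_1$ such that the following holds for large $N$ and $T\in[T_0,2T_0]$. If $h_0$ has a $K_1$-well in an interval $I$, then with probability at least $0.99$ the solutions started from $h_0$ and from $h_0^I$ are equal at time $T$.
\end{lemma}

\begin{proof}
Write $I=[y,y']$, and let $z$ minimize $h_0$ on $I$. Let $A$ and $B$ start from $h_0^{[0,y]}$ and $h_0^{[y,N]}$. Their configurations are ordered, and $h_0=A_0\wedge B_0$. Also
\[
A_0\ge h_0(z)+K_1\sqrt N,\qquad B_0\le h_0(z)+w_z .
\]
By \eqref{eq:barrier},
\[
A_T(0)-B_T(0)\ge K_1\sqrt N-Y,\qquad Y=g^z_T(0)-S_T(0)+\max S_0 .
\]
We have $Y\ge0$ by \eqref{eq:barrier}, and $\Expe Y\le C\sqrt N$ by \eqref{eq:mean}. For large $K_1$, Markov's inequality gives $A_T(0)-B_T(0)\ge\sqrt N$ with probability at least $0.999$. Since $A_T-B_T$ is nondecreasing, the same bound then holds at every $x$. Lemma \ref{le:min} gives $h_T=B_T$.

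Now write $B_0=h_0^I\wedge h_0^{[y',N]}$ and repeat the argument at the bond $N$.
\end{proof}

\subsection{Narrow wells}

\begin{lemma}\label{le:gap}
Fix $\kappa>0$. Let $T=\kappa N^{3/2}$ and $I_\sigma=[y,y']$. The probability that $\hg^y_T$ and $\hg^{y'}_T$ have a discrepancy in $(x_-,x_+]$ tends to zero as $N\to\infty$ and then $\sigma\to0$.
\end{lemma}

\begin{proof}
Let $\eta^-\le\eta^+$ be the configurations of $\hg^{x_-}_T$ and $\hg^{x_+}_T$. By (L2), it suffices to show that they agree on $(y,y']$ with probability tending to one. Let $\xi^-\le\xi^+$ be the pair in (L3) with densities $\frac12\mp K/\sqrt N$, run with the same clocks up to time $T$.

By (L1), $\eta^+$ has $N/2+O(\sqrt N)$ particles in $(y-N,y]$. This bound depends on $\kappa$, but not on $\sigma$ or $K$. In the same interval, $\xi^+$ has $N/2+K\sqrt N+O(\sqrt N)$ particles. So for large $K$, with probability as close to one as we like, there is a site in this interval where $\eta^+<\xi^+$. By (P3), $\eta^+\le\xi^+$ on $(y,\infty)$. In the same way, $\eta^-\ge\xi^-$ on $(-\infty,y']$.

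It remains to show, for fixed $K$, that there is no unused service in $(y,y']$. Each value of the queue length has probability at most $CK/\sqrt N$. So the queue enters this interval with more than $\sigma^{1/4}\sqrt N$ customers, except with probability $CK\sigma^{1/4}$. Inside the interval it decreases by at most the largest partial sum of services minus arrivals, which is $O((\sqrt\sigma+K\sigma)\sqrt N)$. With probability tending to one, it therefore stays above $\frac12\sigma^{1/4}\sqrt N$. The probability of an unused service while it does so is at most $Nq^{\sigma^{1/4}\sqrt N/2}$, which tends to zero.
\end{proof}

\begin{proposition}\label{pr:narrow}
There are $\sigma>0$ and $\kappa\in(0,1)$ such that the following holds for large $N$, with $I_\sigma=[y,y']$ and $T_1=T_0+\kappa N^{3/2}$. With probability at least $0.9$, the solutions $g^y$ and $g^{y'}$ have the same configuration at time $T_1$.
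\end{proposition}

\begin{proof}
Let $T=\kappa N^{3/2}$. By Lemma \ref{le:spread}, we can fix $\kappa$ such that, with probability at least $0.98$, both $g^y_T$ and $g^{y'}_T$ have a $K_1$-well in $J$ and agree on $J$ with the corresponding solutions on $\Z$. By Lemma \ref{le:gap}, we can then fix $\sigma$ such that, with probability at least $0.97$, their difference is in addition constant on $J$. In this case $(g^y_T)^J$ and $(g^{y'}_T)^J$ have the same configuration. Apply Lemma \ref{le:well} to both solutions during the remaining time $T_0$.
\end{proof}

\subsection{Wells at stationarity}

\begin{lemma}\label{le:statwell}
For all $\sigma$ and $K$ there is $p>0$ such that, for large $N$, the height function has a $K$-well in $I_\sigma$ with $\mu_N$-probability at least $p$.
\end{lemma}

\begin{proof}
The limit in (S2) contains an independent Brownian motion, so it has full support among continuous functions vanishing at $0$. Let $3p>0$ be the probability that the limiting height exceeds its value at $\frac12$ by more than $K+1$ everywhere outside $(\frac12-\sigma,\frac12+\sigma)$.

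Take any finite grid in $[0,1]$ that contains $\frac12\pm\sigma$. By (S2), for large $N$ and with probability at least $2p$,
\[
h(xN)>h(N/2)+(K+1)\sqrt N
\]
at all grid points $x$ outside $(\frac12-\sigma,\frac12+\sigma)$. We must control $h$ between the grid points.

Let $\rho=\frac12-K'/\sqrt N$. Run the process from the full configuration together with $S^\rho$, and let time tend to infinity. This yields a coupling of $\eta\sim\mu_N$ with a Bernoulli($\rho$) configuration $\xi$.

If $\rho_R=\frac12$, then $\eta\ge\xi$ by (P2). If $\rho_R<\frac12$, then (P3) applies for large $N$. In this case $\eta\ge\xi$ on $[1,N/2]$ as soon as $\eta$ has more particles than $\xi$ in $(N/2,N]$. By (S2), this fails with probability at most $p/4$ if $K'$ is large.

When $\eta\ge\xi$ on $[1,N/2]$, we have
\[
h(x)-h(x')\ge\sum_{x<i\le x'}\big(\xi(i)-\tfrac12\big)\qquad(x\le x'\le N/2).
\]
Take $x'$ to be the next grid point to the right of $x$. By Donsker's theorem, for a fine enough grid, all these sums exceed $-\sqrt N$ except with probability $p/4$.

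The right half of the interval is treated in the same way with the density $\frac12+K'/\sqrt N$. The total loss of probability is at most $p$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:mc}]
For the lower bound, start from $w_{N/2}$. By Lemma \ref{le:spread}, at time $\kappa N^{3/2}$ we have $h(x_+)-h(N/2)\ge c\sqrt N/\kappa$ with probability close to one. Under $\mu_N$ this difference is $O(\sqrt N)$, by (S2). Hence
\[
\lim_{\kappa\to0}\ \liminf_{N\to\infty}\ d_N(\kappa N^{3/2})=1 .
\]

For the upper bound, note that $w_y\ge S_0-S_0(y)$. By (P1), $\Expe g^y_{T_0}(y)\ge j_*T_0-C$. Together with \eqref{eq:mean}, this gives
\[
\Expe Z_{T_0}=\Expe\big[g^N_{T_0}(0)+g^0_{T_0}(N)-g^N_{T_0}(N)-g^0_{T_0}(0)\big]\le C\sqrt N .
\]
By Markov's inequality and \eqref{eq:Z}, there is $K_0$ such that
\begin{equation}\label{eq:K0}
\Prob\big(Z_{kT_0}>K_0\sqrt N\big)\le2^{-k}\qquad\text{for every }k\ge1 .
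\end{equation}
The constant $K_0$ does not depend on $k$, which allows the following order of choices. Take $\sigma$ and $T_1$ from Proposition \ref{pr:narrow}. Take $p$ from Lemma \ref{le:statwell} with $K=K_0+K_1$. Finally, take $k$ with $2^{-k}\le p/2$.

Run a solution started from $\mu_N$ with the same clocks as $g^0$ and $g^N$. With probability at least $p/2$, at time $kT_0$ it has a $(K_0+K_1)$-well in $I_\sigma$, and $Z_{kT_0}\le K_0\sqrt N$. On this event, both $g^0_{kT_0}$ and $g^N_{kT_0}$ have a $K_1$-well in $I_\sigma=[y,y']$.

Condition on the clocks up to time $kT_0$, and run for a further time $T_1$. By Lemma \ref{le:well}, with probability at least $0.98$, the two solutions end up equal to those started from $(g^0_{kT_0})^{I_\sigma}$ and $(g^N_{kT_0})^{I_\sigma}$. The configurations of these two functions lie between those of $w_y$ and $w_{y'}$. By (P2) and Proposition \ref{pr:narrow}, they merge with probability at least $0.9$. Therefore
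\begin{equation}\label{eq:mcpos}
\Prob\big(Z_{kT_0+T_1}=0\big)\ge0.4\,p
\end{equation}
for all large $N$. Since $kT_0+T_1\le CN^{3/2}$, the theorem follows from \eqref{eq:Z}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:gap}]
Let $\varphi$ be an eigenfunction with eigenvalue $\lambda\ne0$. It is not constant. For any two configurations, the basic coupling gives
\[
|e^{\lambda t}|\,|\varphi(\eta)-\varphi(\eta')|\le\Prob(Z_t>0)\max_{\zeta,\zeta'}|\varphi(\zeta)-\varphi(\zeta')| .
\]
Hence $e^{t\operatorname{Re}\lambda}\le\Prob(Z_t>0)$. Now use \eqref{eq:mcpos} or \eqref{eq:coexpos}.
\end{proof}

\appendix

\section{Auxiliary lemmas}\label{ap:aux}

\subsection{Proof of Lemma \ref{le:var}}
Take $x=0$; the other case is symmetric. Since $\alpha(\rho)(1-\rho)-\gamma\rho=j(\rho)$,
\[
S^\rho_t(0)-S^\rho_0(0)-j(\rho)t=\mathcal M_t-(\alpha(\rho)+\gamma)\int_0^t\big(\eta_s(1)-\rho\big)\,ds,
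\]
where $\mathcal M$ is a martingale with $\Expe\mathcal M_t^2\le Ct$. Doob's inequality controls the first term.

Let $\mathcal L$ be the generator, and take expectations under the product measure. For any function $\varphi$, let $\nabla\varphi$ be the change in $\varphi$ when site $1$ is switched from empty to occupied. Then
\[
\big|\Expe[(\eta(1)-\rho)\varphi]\big|=\rho(1-\rho)\,|\Expe\nabla\varphi|\le C\,\big(\Expe[\varphi\,(-\mathcal L\varphi)]\big)^{1/2},
\]
because the Dirichlet form contains the term of the clock $\alpha(\rho)$. Thus $V=\eta(1)-\rho$ has $H_{-1}$ norm at most $C$. For any stationary Markov chain, reversible or not,
\[
\Expe\sup_{s\le t}\Big(\int_0^sV(\eta_u)\,du\Big)^2\le24\,t\,\|V\|_{-1}^2
\]
by \cite[Lemma 2.4]{KLO12}. This completes the proof. \qed

\subsection{Proof of Lemma \ref{le:chain}}
Subdivide $[0,T]$ dyadically, down to intervals whose length lies in $[1,2)$. Every subinterval of $[0,T]$ is a union of at most two dyadic intervals from each generation, together with at most two pieces of intervals of the last generation.

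The probability that $X_t-j_*t$ increases by more than $\lambda2^{-k/6}T^{1/3}$ over some interval of generation $k$ is at most $C2^k\exp(-(\lambda2^{k/6})^c)$. The probability that some interval of the last generation contains more than $\lambda T^{1/3}$ rings is at most $CTe^{-\lambda T^{1/3}}$. For $\lambda\ge1$, these bounds sum to at most $C'e^{-\lambda^{c'}}$. Outside these events, $U_T(X)\le C\lambda T^{1/3}$. \qed

\end{document}
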